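\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\pr}{\mathbf P}
\newcommand{\ev}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Hm}{\mathcal H^D}
\newcommand{\CT}{\mathcal T}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Polynomial superconcentration for the isoperimetric constant of an isotropic random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cheeger constant $\phi(n)$ of $\R^d/n\Z^d$ when surface area is weighted by a Poisson field of weak spots, a rotation invariant analogue of supercritical percolation. The Efron--Stein inequality bounds the variance of $\phi(n)$ by $Cn^{-(d+1)}$. We prove that this bound can be improved by a power of $n$ if and only if $d\le4$. The disorder is not assumed to be weak.
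\end{abstract}

\section{Introduction}

For $d\ge2$ and $n\in\mathbb N$ let $\T^d(n)=\R^d/n\Z^d$, and let $\om$ be a Poisson point process on it with intensity $\lambda>0$ and law $\pr$. Fix a nondecreasing $C^2$ function $\Psi:[0,\infty)\to(0,1]$ with $\Psi'(0)>0$ and $\Psi=1$ on $[1,\infty)$, and put
\[
a_\om(y)=\Psi\big(\dist(y,\om)^2\big).
\]
Each point of $\om$ is a weak spot through which it is cheap to cut, like a closed edge in bond percolation. Write $D=d-1$. For a set $A$ of finite perimeter, with reduced boundary $\partial^*A$ and volume $|A|$, let
\[
\Per_\om(A)=\int_{\partial^*A}a_\om\,d\Hm,\qquad v(A)=\min\{|A|,|A^c|\}.
\]
Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d,\lambda,\Psi$ and may vary between occurrences. We always take $n$ large, depending on all fixed parameters.

\begin{defn}
The Cheeger constant of the medium is
\[
\phi=\phi(n)=\min_{A:\,v(A)>0}\frac{\Per_\om(A)}{v(A)}.
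\]
A set attaining the minimum is called a Cheeger set.
\end{defn}

For the giant component of supercritical percolation on the lattice, Benjamini and Mossel \cite{BM} and Mathieu and Remy \cite{MR} showed that the Cheeger constant has order $1/n$. Limits and shape theorems were obtained in \cite{BLPR,G1,G2}. Its fluctuations were first studied by Procaccia and Rosenthal.

\begin{thm}[\cite{PR}]
For supercritical bond percolation on $\Z^d/n\Z^d$, the variance of the Cheeger constant of the giant component is $O(n^{-d})$.
\end{thm}

The quantity $n^d\phi$ is essentially the weight of a minimal surface of dimension $D$. For such a weight the Efron--Stein bound is $O(n^D)$, which corresponds to $O(n^{-(d+1)})$ for $\phi$. Benjamini, Kalai and Schramm \cite{BKS} used Talagrand's inequality to gain a logarithm for geodesics. Dembin and Garban did the same for surfaces.

\begin{thm}[\cite{DG}]
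Give the edges of $\Z^d$ i.i.d.\ capacities taking two positive values. If $h$ is a large enough constant, the minimal cut between the top and the bottom of $[0,n]^{D}\times[0,hn]$ has variance $O(n^{D}/\log n)$.
\end{thm}

In the physics literature the true gain is predicted to be a power of $n$ when $D<4$ \cite{HH,Fis}. For geodesics in rotationally invariant media, a power gain was recently proved by Basu, Sidoravicius and Sly \cite{BSS}; see also Armstrong and Bou-Rabee \cite{AB}. These arguments concern paths, which can be joined at points. Joining two surfaces along a prescribed boundary costs order $n^{D-1}$, which for $D\ge2$ is at least as large as the fluctuations to be estimated. As far as we know, no power gain has been proved for minimal surfaces of dimension two or more. Our main theorem gives one, and identifies the dimensions in which it occurs.

\begin{thm}\label{main}
\begin{enumerate}
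\item[(i)] If $d\in\{2,3,4\}$, there are $\ep,\xi>0$ such that
\[
\var(\phi)\le\frac{\xi}{n^{d+1+\ep}}.
\]
\item[(ii)] If $d\ge5$, then $\var(\phi)=n^{-(d+1)+o(1)}$.
\end{enumerate}
\end{thm}

The proof also bounds the roughness of Cheeger sets.

\begin{thm}\label{height}
Choose a Cheeger set by any measurable rule. With probability tending to one, its boundary lies within distance $n^\kappa$ of the union of two parallel coordinate hyperplanes. This holds for some $\kappa<(5-d)/4$ if $d\le4$, and for every $\kappa>0$ if $d\ge5$.
\end{thm}

These theorems do not cover the lattice model of \cite{PR}. We use that $\Psi(0)>0$, that the medium is isotropic, and that volume preserving maps preserve the Poisson law. On $\Z^4$, weak disorder leaves an axis-parallel interface pinned \cite{BGP}, so part (i) is not expected to hold there in general.

The main ingredient is a gain of a constant factor at every scale. If the Efron--Stein inequality were nearly sharp in a vertical column, the energy would be nearly a sum of independent contributions from narrower columns. Since the energy is a minimum, each contribution could depend only on a few thin horizontal bands. When $d\le4$, a shear that moves these bands off themselves is too cheap to change the energy noticeably, which is a contradiction. The use of a shift comes from \cite{BKS}. Deforming the disorder to turn concentration of the energy into a height bound follows Dembin, Elboim, Hadas and Peled \cite{DEHP}. They treat a model with quadratic energy and obtain the height exponent $(4-D)/4$. To do this for perimeters we use the first variation, in the spirit of Allard \cite{All}, together with homogenization, in the spirit of Avellaneda and Lin \cite{AL}. The lower bound in part (ii) is a perturbation argument of the kind used by Chatterjee \cite{Cha}.

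\section{The Cheeger constant}

We begin with notation. Points are written $(x,z)\in\T^D(n)\times\T^1(n)$, and the last direction is called vertical. A \emph{scale} is a number $n2^{-k}$ with $k\ge0$ an integer. We write $\partial A$ for the support of the perimeter measure of $A$, and $W^+$ for the closed $1$-neighbourhood of a set $W$. The symbols $\ev_W$ and $\var_W$ denote expectation and variance over $\om\cap W$, with the rest of $\om$ fixed. If $W\subset W_1\cup\dots\cup W_k$, then for any random variable $Z$,
\begin{equation}\label{cover}
\|Z-\ev_WZ\|_p\le2\sum_j\|Z-\ev_{W_j}Z\|_p .
\end{equation}

\begin{defn}
Let $\mathcal S_i$ be the family of slabs of width $n/2$ perpendicular to $e_i$. For $1\le i\le d$ set
\[
F_0(A)=\frac{n^d}{2}\,\frac{\Per_\om(A)}{v(A)},\qquad
F_i(A)=F_0(A)+\frac1n\Big(\min_{S\in\mathcal S_i}|A\triangle S|-\frac{n^d}4\Big)_+ .
\]
Let $f_i=\min F_i$ for $0\le i\le d$, and $f=f_d$.
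\end{defn}

Thus $f_0=n^d\phi/2$. The variables $f_1,\dots,f_d$ have the same law and are invariant under translations of $\om$. Minimizers exist by compactness and lower semicontinuity.

\begin{lem}\label{basic}
Let $A$ minimize $F_i$, where $0\le i\le d$. Then $f_i\le2n^D$, $v(A)\ge cn^d$, and
\begin{equation}\label{almost}
\Per_\om(A)\le\Per_\om(A')+Cn^{-1}|A\triangle A'|\quad\text{for all }A'.
\end{equation}
For $y\in\partial A$ and $r\le n$, both $A$ and $A^c$ have volume at least $cr^d$ in $B(y,r)$, and
\begin{equation}\label{density}
cr^D\le\Hm(\partial A\cap B(y,r))\le Cr^D .
\end{equation}
Finally, for every cube $U$ of side $r\in[1,n]$ and every $p\ge1$,
\begin{equation}\label{apriori}
\|f_i-\ev_Uf_i\|_p\le C\sqrt p\,r^{D/2}.
\end{equation}
\end{lem}

\begin{proof}
Comparison with a slab gives $f_i\le2n^D$, hence $\Per_\om(A)\le 2n^D$. The isoperimetric inequality $\Per(A)\ge cv(A)^{D/d}$ then gives $v(A)\ge cn^d$. With respect to $|A\triangle A'|$, the function $v$ is $1$-Lipschitz and the second term of $F_i$ is $1/n$-Lipschitz. So \eqref{almost} follows from $F_i(A)\le F_i(A')$. Since $\Psi(0)\le a_\om\le1$, the volume and area bounds are the standard density estimates for quasi-minimizers. They are obtained by comparing $A$ with $A\setminus B(y,r)$ and $A\cup B(y,r)$, as in \cite[Chapter 21]{Mag}. They imply that $\partial A$ and $\partial^*A$ differ by an $\Hm$-null set.

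For \eqref{apriori} we use Talagrand's convex distance inequality \cite{Tal} in the following form. Let $Z$ be a function of independent coordinates $\om_j$. Suppose that for each $\om$ there are $b_j\ge0$ with $\sum b_j^2\le b^2$ and $Z(\om')\le Z(\om)+\sum b_j\ind\{\om_j\ne\om'_j\}$ for all $\om'$. Then
\begin{equation}\label{tal}
\pr(|Z-\operatorname{Med}Z|\ge t)\le4e^{-t^2/4b^2}.
\end{equation}
Fix $\om$ outside $U$ and divide $U$ into cubes $U_j$ with side in $[1,2]$. Using $A$ as a competitor for $\om'$, we may take $b_j=C\Hm(\partial A\cap U_j^+)$. By \eqref{density}, $\sum b_j^2\le C\sum b_j\le Cr^D$.
\end{proof}

Fix $\alpha\in(0,1/2)$; we will only look at scales above $n^\alpha$. The next two lemmas are consequences of qualitative homogenization and are proved in the Appendix.

\begin{lem}\label{slab}
There are events $G_n$ with $\pr(G_n^c)\le e^{-n^{\alpha/2}}$, and numbers $n^{-1/2}\le\delta_n\to0$, with the following property. On $G_n$, each minimizer of $F_i$, $0\le i\le d$, agrees with a slab outside the $\delta_nn$-neighbourhood of the boundary of that slab. The slab belongs to $\mathcal S_i$ if $i\ge1$, and to $\bigcup_j\mathcal S_j$ if $i=0$.
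\end{lem}

In particular $f_0=\min_{1\le i\le d}f_i$ on $G_n$. From now on $A$ is a measurably chosen minimizer of $F_d$. On $G_n$ its boundary consists of two \emph{sheets}, one near each face of the slab, and every vertical line meets both.

\begin{defn}
On $G_n$, let $\osc(x,r)$ be the maximum, over the two sheets $S$, of the diameter of $\{z:(y,z)\in S,\ |y-x|\le r\}$. For a small parameter $\gamma>0$ and a scale $\rho$, let
\[
H_n(\rho)=G_n\cap\{\osc(x,\rho)\le\gamma\rho\text{ for all }x\}.
\]
For $y\in\partial^*A$, let $\nu$ be the unit normal, and let $\eta$ be the vector to $y$ from a nearest point of $\om$ if $\dist(y,\om)<1$, and $\eta=0$ otherwise. The \emph{stress} is the symmetric matrix valued measure
\[
T=\big[a_\om(I-\nu\otimes\nu)+2\Psi'(|\eta|^2)\,\eta\otimes\eta\big]\,\Hm|_{\partial^*A}.
\]
A \emph{field of scale $r$} is a smooth divergence free vector field $X$ with $|\nabla^kX|\le r^{1-k}$ for $k=0,1,2$. We write $\CT(X)=\int\nabla X:dT$.
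\end{defn}

Note that $|T|\le C\Hm|_{\partial A}$. On $H_n(\rho)$, for all $r\ge\rho$, we have $\osc(x,r)\le C\gamma r$. By \eqref{density}, the area of $\partial A$ above $B(x,r)$ is then at most $Cr^D$.

\begin{lem}\label{local}
There are $\beta,\gamma_0,C>0$ such that the following holds for fixed $\gamma\le\gamma_0$ and $R\ge2$. Let $\rho\in[n^\alpha,\sqrt{\delta_n}\,n]$ be a scale and let $\om\in H_n(\rho)$.
\begin{enumerate}
\item[(a)] If $S_Q$ is the part of a sheet above a cube $Q\subset\T^D(n)$ of side $\rho$, then for every trace free matrix $\mathsf E$,
\[
\Big|T(S_Q):\mathsf E-\beta\rho^D\sum_{i<d}\mathsf E_{ii}\Big|\le C\gamma\rho^D|\mathsf E| .
\]
\item[(b)] If $\osc(x,R\rho)\le\gamma R\rho/2$ for all $x$, then $\om\in H_n(\rho/2)$.
\end{enumerate}
\end{lem}

Our first claim describes the effect of deforming the medium.

\begin{clm}\label{deform}
Let $1\le r\le n$. Let $X$ be a field of scale $r$ that vanishes outside a set $W$, and let $\Phi_t$ be its flow. Let $\mathcal E\subset G_n$ be an event on which $\Hm(\partial A\cap W^+)\le C_0r^D$. There are $t_0,C>0$, depending also on $C_0$, such that on $\mathcal E$, for $|t|\le t_0$,
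\begin{equation}\label{semi}
f(\Phi_t\om)\le f(\om)+t\vartheta\,\CT(X)+Cr^D(t^2+|t|/r),
\end{equation}
where $\vartheta=n^d/(2v(A))\in[1,C]$. Moreover, for all $p\ge1$,
\begin{equation}\label{noise}
\|\CT(X)\ind_{\mathcal E}\|_{2p}\le Cr^{D-1}+C\big(r^D\|f-\ev_Wf\|_p\big)^{1/2}.
\end{equation}
\end{clm}

\begin{proof}
Use $\Phi_tA$ as a competitor for $\Phi_t\om$. It has the same volume as $A$, and $|\Phi_tA\triangle A|\le C|t|n^d$. So the second term of $F_d$ vanishes for both sets if $t_0$ is small. For $y\in\partial^*A$, the tangential Jacobian of $\Phi_t$ is
\[
1+t(I-\nu\otimes\nu):\nabla X(y)+O(t^2).
\]
If $\dist(y,\om)<1$, then
\[
\Phi_t(y)-\Phi_t(y-\eta)=\eta+t\nabla X(y)\eta+O(t^2+|t|/r).
\]
Since $y-\eta\in\om$ and $\Psi$ is nondecreasing, this gives
\[
a_{\Phi_t\om}(\Phi_ty)\le a_\om(y)+2t\Psi'(|\eta|^2)\,\eta\cdot\nabla X(y)\eta+C(t^2+|t|/r).
\]
The same bound is trivial if $\dist(y,\om)\ge1$. The error terms vanish for $y\notin W^+$. Multiplying and integrating gives \eqref{semi}.

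Let $Y=f-\ev_Wf$. The flow preserves the law of $\om$ and fixes the complement of $W$. So $f\circ\Phi_t-f=Y\circ\Phi_t-Y$, and $Y\circ\Phi_t$ has the law of $Y$. Using \eqref{semi} with both signs, we get on $\mathcal E$, for $0<t\le t_0$,
\[
t|\CT(X)|\le|Y|+|Y\circ\Phi_t|+|Y\circ\Phi_{-t}|+Cr^D(t^2+t/r).
\]
Hence
\[
\pr\big(\mathcal E,\ |\CT(X)|>C(r^Dt+r^{D-1})\big)\le3\pr(|Y|>r^Dt^2).
\]
After enlarging $C$ this also holds for $t>t_0$, because $|\CT(X)|\le Cr^D$ on $\mathcal E$. Integrating the tail gives \eqref{noise}.
\end{proof}

Next we turn bounds on $\CT$ into bounds on the height. Call a field of scale $r$ \emph{localized} if it is supported in $B(x,64dr)\times[-3r,3r]$ for some $x$. Let $X_k$ denote its vertical translate by $kr$, for $0\le k<n/r$.

\begin{clm}\label{oscillation}
For every $\zeta_0\in(0,1/8]$ there are $\gamma,C>0$, depending also on $\zeta_0$, with the following property. Let $\zeta\in[\zeta_0,3/4]$ and $q\ge2D/\zeta_0$. Let $\rho$ be as in Lemma~\ref{local}, and let $\Theta(r)=\theta r^\zeta$ satisfy $\Theta(\rho)\ge\gamma\rho$. Suppose that for every scale $r\in[\rho,n/64]$ and every localized field $X$ of scale $r$,
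\begin{equation}\label{hyp}
\big\|\max_k|\CT(X_k)|\,\ind_{H_n(\rho)}\big\|_q\le r^{D-1}\Theta(r).
\end{equation}
Then $\|\osc(x,r)\ind_{H_n(\rho)}\|_q\le C\Theta(r)$ for all $x$ and all $r\ge\rho$.
\end{clm}

\begin{proof}
Work on $H_n(\rho)$, and include its indicator in all norms. The constants below do not depend on $\gamma$. Set
\[
\Gamma=\sup_{x,\ r\ge\rho}\|\osc(x,r)\|_q/\Theta(r)<\infty .
\]
Fix one of the two sheets $S$, lift it to $\T^D(n)\times\R$, and put $h(y)=\max\{z:(y,z)\in S\}$.

\emph{Step 1.} Let $r\in[\rho,n/64]$ be a scale. Let $u$ be a smooth deterministic function on $\T^D(n)$, supported in $B(x,64dr)$, with $|\nabla^ku|\le Cr^{-k}$ for $k\le6$. We show that
\begin{equation}\label{wavelet}
\Big\|r^{4-D}\int h\,\Delta^2u\Big\|_q\le C(1+\gamma\Gamma)\Theta(r).
\end{equation}
Let $z_0=h(x)$ and $o=\osc(x,128dr)$, so that $o\le C\gamma r\le r$. Choose $k$ with $|z_0-kr|\le r/2$. Let $\chi$ be a smooth function equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Define
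\[
Y(y,z)=r^3\chi\Big(\frac{z-kr}r\Big)\Big[\nabla u+\frac{(z-z_0)^2}2\nabla\Delta u\Big],\qquad X=(-\partial_zY,\ \operatorname{div}_yY).
\]
Expand $(z-z_0)^2$ about $z=kr$. This shows that $X$ is a linear combination, with bounded coefficients, of the $k$-th translates of three deterministic localized fields of scale $r$. So \eqref{hyp} gives $\|\CT(X)\|_q\le Cr^{D-1}\Theta(r)$.

The field $X$ vanishes near the other sheet. Near $S$, with $s=r^3\Delta u$, it equals
\[
\Big(-(z-z_0)\nabla s,\ s+\tfrac12(z-z_0)^2\Delta s\Big).
\]
On $S$ the symmetric part of $\nabla X$ is therefore $(z-z_0)\mathsf E(y)+O(o^2/r^2)$, where $\mathsf E=\operatorname{diag}(-\nabla^2s,\Delta s)$. The matrix $\mathsf E$ is trace free, $|\mathsf E|\le C/r$ and $|\nabla\mathsf E|\le C/r^2$. Also $o^2/r^2\le C\gamma o/r$.

Divide $\T^D(n)$ into cubes $Q$ of side $\rho$, with centres $y_Q$. At most $C(r/\rho)^D$ of them meet the support of $u$. On $S_Q$, the matrix $(z-z_0)\mathsf E(y)$ differs by at most $C\gamma\rho/r$ from the constant matrix $(h(y_Q)-z_0)\mathsf E(y_Q)$, whose norm is at most $Co/r$. Apply Lemma~\ref{local}(a) to these constant matrices and sum over $Q$. Replacing the resulting Riemann sum by an integral costs an error of the same size. As $\int\Delta s=0$, we obtain
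\[
\Big|\CT(X)+\beta\int h\,\Delta s\Big|\le C\gamma r^{D-1}(o+\rho).
\]
This proves \eqref{wavelet}.

\emph{Step 2.} Take a radial $g\in C_c^\infty(B(0,1))$ on $\R^D$ with $\int g=1$ and $\int|y|^2g=0$. Let $g_r=r^{-D}g(\cdot/r)$. A radial, compactly supported function of integral zero is the Laplacian of a radial, compactly supported function. Applying this twice gives $g_1-g_2=\Delta^2u_0$ with $u_0\in C_c^\infty(B(0,2))$.

For scales $\rho\le r<n/64$ put $h_r=h*(g_r-g_{2r})$, and for $r=n/64$ put $h_r=h*(g_r-n^{-D})$. Each of these kernels has the form $r^{4-D}\Delta^2u$ with $u$ as in Step 1. For the last one, solve the equation on the torus. The same is true of $r$ times a first derivative of a kernel. So \eqref{wavelet} bounds the $L^q$ norms of both $h_r(y)$ and $r\nabla h_r(y)$.

Up to an additive constant, $h*g_\rho=\sum_rh_r$, and $|h-h*g_\rho|\le C\gamma\rho$. Therefore
\begin{align*}
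\|h(y)-h(y')\|_q&\le C\gamma\rho+C(1+\gamma\Gamma)\sum_r\min\{1,|y-y'|/r\}\,\Theta(r)\\
&\le C(1+\gamma\Gamma)\,\Theta(|y-y'|\vee\rho).
\end{align*}
Now chain through the grids whose mesh $r'$ is a scale between $\rho$ and $r$. The grid of mesh $r'$ has at most $C(r/r')^D$ points near $B(x,r)$. Since $D/q\le\zeta/2$,
\[
\|\osc(x,r)\|_q\le C\gamma\rho+C(1+\gamma\Gamma)\sum_{r'\le r}(r/r')^{D/q}\,\Theta(r')\le C(1+\gamma\Gamma)\Theta(r).
\]
Thus $\Gamma\le C(1+\gamma\Gamma)$, and the claim follows for small $\gamma$.
\end{proof}

Fix $\zeta_0$ and the corresponding $\gamma$. Let $\rho_n$ be the smallest scale that is at least $n^\alpha$, and let $H_n=H_n(\rho_n)$. We now estimate the probability of this event.

\begin{clm}\label{flat}
We have $\pr(H_n^c)\le e^{-\frac12\log^2n}$.
\end{clm}

\begin{proof}
Let $q=\log^2n$. A localized field of scale $r$ is supported in a cube of side $Cr$, so \eqref{density} lets us apply Claim~\ref{deform} with $\mathcal E=G_n$. Combine \eqref{noise} with \eqref{apriori}. Taking the maximum over at most $n$ translates costs a factor $n^{1/q}\le e$. This gives
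\begin{equation}\label{crude}
\big\|\max_k|\CT(X_k)|\,\ind_{G_n}\big\|_q\le Cr^{D-1}\big(1+r^{(4-D)/4}\big)\log n .
\end{equation}
So for every scale $\rho\in[n^\alpha,\sqrt{\delta_n}\,n]$, condition \eqref{hyp} holds with $\Theta(r)=\gamma\rho(r/\rho)^{3/4}$. Claim~\ref{oscillation} gives
\[
\|\osc(x,2R\rho)\ind_{H_n(\rho)}\|_q\le C\gamma\rho R^{3/4}\le\gamma R\rho/(2e)
\]
for a large constant $R$. By Markov's inequality, a union bound over integer points $x$, and Lemma~\ref{local}(b),
\[
\pr\big(H_n(\rho)\setminus H_n(\rho/2)\big)\le n^De^{-q}.
\]
For the largest scale $\rho\le\sqrt{\delta_n}\,n$, Lemma~\ref{slab} gives $H_n(\rho)=G_n$. Summing over scales completes the proof.
\end{proof}

For the next two statements assume $d\le4$, and take $\zeta_0=1/8$ and $p=100$. A \emph{column of side $r$} is a set $B=\hat B\times\T^1(n)$, where $\hat B\subset\T^D(n)$ is a cube of side $r$. By translation invariance, the quantities
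\[
\sigma(r)=\|f-\ev_Bf\|_p,\qquad V(r)=\|\var_Bf\|_{p/2}\le\sigma(r)^2
\]
do not depend on the position of $B$. For $\ep\in(0,1/8)$, let $M$ be the least number such that $M\ge\rho_n^2$ and
\begin{equation}\label{envelope}
\sigma(r)\le\Sigma(r):=Mr^{D/2-\ep}\qquad\text{for all scales }r\in[\rho_n,n].
\end{equation}
Our goal is to show that $M=\rho_n^2$ for suitable $\ep$. The constants below do not depend on $\ep$, $\alpha$ or $M$.

\begin{lem}\label{moments}
Let $r\ge\rho_n$ be a scale, and let $X$ be a field of scale $r$ supported above a ball of radius $64dr$. Then, for every $x$,
\[
\|\CT(X)\ind_{H_n}\|_{2p}^2\le Cr^D\Sigma(r),\qquad\|\osc(x,dr)\ind_{H_n}\|_{2p}^2\le Cr^{2-D}\Sigma(r).
\]
\end{lem}

\begin{proof}
The first bound follows from \eqref{noise}, \eqref{cover} and \eqref{envelope}. If $X$ is localized and $\varepsilon_k$ are signs, then $c\sum_k\varepsilon_kX_k$ is a field to which the first bound applies. Moreover, $\max_k|\CT(X_k)|$ is at most the average of $|\sum_k\varepsilon_k\CT(X_k)|$ over all choices of signs. So \eqref{hyp} holds with $q=2p$ and
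\[
\Theta(r)=C\big(r^{2-D}\Sigma(r)\big)^{1/2}=C\sqrt M\,r^{(4-D)/4-\ep/2}.
\]
The exponent lies in $[1/8,3/4]$, and $\Theta(\rho_n)\ge\rho_n$. Claim~\ref{oscillation} gives the second bound.
\end{proof}

The following claim is the gain over the Efron--Stein inequality.

\begin{clm}\label{gain}
There are $c_0\in(0,1)$ and $C$ with the following property. Let $K$ be a sufficiently large power of two with $K^\ep\le2$. Then for all scales $\ell\ge\rho_n$ with $L=K^2\ell\le n$,
\[
V(L)\le(1-c_0)K^{2D}V(\ell)+CK^{-2/5}\Sigma(L)^2 .
\]
\end{clm}

\begin{proof}
Fix a column $\mathbf B$ of side $L$. Divide it into columns $Q$ of side $r=K\ell$, and divide these into columns $B$ of side $\ell$. Call $Q$ or $B$ \emph{central} if it lies in the concentric column of side $L/2$. A fraction $2^{-D}$ of the columns $B$ are central.

Condition on $\om$ outside $\mathbf B$. Write $\pr',\ev',\var'$ for the conditional probability, mean and variance, and $|\cdot|_k$ for the norm of $L^k(\pr')$. By Claim~\ref{flat} and the bound $f\le2n^D$, the conditionings with $\pr'(H_n^c)>1/100$ contribute $o(1)$ to $V(L)$. We may discard them. Put
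\[
g_B=\ev'[f\mid\om\cap B]-\ev'f,\qquad R_B=f-\ev_Bf-g_B,
\]
\[
v_B=\ev'\var_Bf=|g_B|_2^2+|R_B|_2^2 .
\]
In the Hoeffding decomposition of $f$ with respect to the columns $B$, the function $g_B$ is the term indexed by $\{B\}$. The function $R_B$ is the sum of the terms indexed by larger sets containing $B$. Hence
\begin{equation}\label{hoeff}
\var'f\le\sum_B\big(v_B-\tfrac12|R_B|_2^2\big).
\end{equation}
We will show that, for central $B$, $|g_B|_2^2\le C|R_B|_2^2$ up to a small error.

\emph{Step 1: bands.} Let $o_Q=\osc(x_Q,dr)$, where $x_Q$ is the centre of $\hat Q$, and let $w_0=2+100\max_Q\ev'[o_Q\ind_{H_n}]$. Divide $\T^1(n)$ into half-open arcs of equal length $w\in[w_0,2w_0]$. The number $w$ depends only on $\om$ outside $\mathbf B$, and $w\le Cr\le Cn/K$. By Lemma~\ref{moments},
\begin{equation}\label{width}
L^{D-2}\|w\|_{2p}^2\le CK^{D/p+D-2}\,\Sigma(r)\le CK^{D/p+D/2-2}\,\Sigma(L)\le CK^{-2/5}\Sigma(L).
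\end{equation}
The last inequality is where $D\le3$ is needed.

Fix a central $Q$. Say that an arc $I$ is \emph{met} if $\partial A$ comes within distance $1$ of $\hat Q\times I$. The event $\mathcal G=H_n\cap\{o_Q\le w-2\}$ has $\pr'$-probability at least $0.98$. On it, at most four arcs are met. So the numbers $\pi(I)=\pr'(\mathcal G,\ I\text{ is met})$ sum to at most $4$.

Call $I$ \emph{heavy} if $\pi(I)\ge1/10$. There are at most $40$ heavy arcs. The remaining arcs can be split into at most $41$ groups, each of total $\pi$-mass at most $1/5$. For such a group $J$, the event $\mathcal A_J$ that no arc of $J$ is met has $\pr'(\mathcal A_J)\ge3/4$.

\emph{Step 2: $g_B$ depends mainly on the heavy arcs.} Let $B\subset Q$, and obtain $\tilde\om$ from $\om$ by resampling it in $\hat B\times\bigcup_{I\in J}I$. On $\mathcal A_J$ this does not change $F_d(A)$, so $f(\tilde\om)\le f(\om)$. It never changes $\ev_Bf$. Therefore
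\[
\Delta_J:=g_B(\tilde\om)-g_B(\om)\le R_B(\om)-R_B(\tilde\om)\qquad\text{on }\mathcal A_J .
\]
Let $\pi_{B,J}=\pr'(\mathcal A_J\mid\om\cap B)$. The variable $\Delta_J$ depends only on $\om\cap B$ and on the new points. Squaring its positive part, we get $\ev'[\pi_{B,J}(\Delta_J)_+^2]\le4|R_B|_2^2$. By Cauchy--Schwarz,
\[
\ev'(\Delta_J)_+^2\le8|R_B|_2^2+4|g_B|_4^2\,\pr'(\pi_{B,J}<1/2)^{1/2}.
\]
The columns $B$ are independent, so Chebyshev's inequality gives
\[
\sum_{B\subset Q}\pr'(\pi_{B,J}<1/2)\le16\sum_{B\subset Q}\var'\pi_{B,J}\le16\var'\ind_{\mathcal A_J}\le4 .
\]
Let $\bar g_B$ be the conditional expectation of $g_B$ given the points of $\om\cap B$ whose heights lie in heavy arcs. By the Efron--Stein inequality, $|g_B-\bar g_B|_2^2\le\sum_J\ev'(\Delta_J)_+^2$. Thus
\begin{equation}\label{bands}
|g_B-\bar g_B|_2^2\le C|R_B|_2^2+e_B,\qquad\sum_{B\subset Q}e_B\le C\Big(\sum_{B\subset Q}|g_B|_4^4\Big)^{1/2},
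\end{equation}
for some numbers $e_B\ge0$. By Jensen's inequality, the unconditional $L^p$ norm of $|g_B|_4$ is at most $\sigma(\ell)$. Summing over the central $Q$,
\begin{equation}\label{err1}
\Big\|\sum_{B\text{ central}}e_B\Big\|_{p/2}\le CK^{3D/2}\Sigma(\ell)^2\le CK^{-D/2}\Sigma(L)^2 .
\end{equation}

\emph{Step 3: shearing.} Let $s$ be a smooth function on $\T^D(n)$ that is supported in the base of $\mathbf B$, equals $1$ on the central cube, and satisfies $|\nabla^ks|\le CL^{-k}$ for $k\le2$. For $1\le j\le1600$ let
\[
\tau_j(x,z)=(x,z+jws(x)).
\]
This is the flow of the field $X=cLs(x)e_d$, of scale $L$, at time $t=jw/(cL)\le C/K\le t_0$. It preserves $\pr'$ and maps each $B$ onto itself. Hence
\[
\sum_B|g_B\circ\tau_j-g_B|_2^2\le|f\circ\tau_j-f|_2^2 .
\]
The positive part of $f\circ\tau_j-f$ is bounded on $H_n$ by \eqref{semi}. The negative part has the same law as the positive part of $f\circ\tau_j^{-1}-f$, which is bounded in the same way. As $w\ge2$,
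\[
|f\circ\tau_j-f|_2\le C\frac wL\,|\CT(X)\ind_{H_n}|_2+Cw^2L^{D-2}+Cn^D\,\pr'(H_n^c)^{1/2}.
\]
Take the unconditional $L^p$ norm. H\"older's inequality, Lemma~\ref{moments}, \eqref{width} and Claim~\ref{flat} give
\begin{equation}\label{err2}
\Big\|\sum_B|g_B\circ\tau_j-g_B|_2^2\Big\|_{p/2}\le CK^{-2/5}\Sigma(L)^2 .
\end{equation}

On a central $Q$, the map $\tau_j$ rotates the arcs by $j$ places. There are more than $1600$ arcs, and the heavy ones have at most $40\cdot39<1600$ nonzero differences. So for some $j\le1600$ the set of heavy arcs is disjoint from its rotation by $j$. For this $j$ and every $B\subset Q$, the centred variables $\bar g_B$ and $\bar g_B\circ\tau_j$ are independent. Consequently $|\bar g_B|_2\le|\bar g_B\circ\tau_j-\bar g_B|_2$, and
\[
|g_B|_2\le3|g_B-\bar g_B|_2+|g_B\circ\tau_j-g_B|_2 .
\]
Together with \eqref{bands}, this shows that for every central $B$,
\[
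v_B\le C|R_B|_2^2+Ce_B+C\sum_{j\le1600}|g_B\circ\tau_j-g_B|_2^2 .
\]
Substituting in \eqref{hoeff}, we obtain
\[
\var'f\le\sum_{B\text{ not central}}v_B+(1-c)\sum_{B\text{ central}}v_B+C\sum_{B\text{ central}}\Big(e_B+\sum_{j\le1600}|g_B\circ\tau_j-g_B|_2^2\Big).
\]
By Jensen's inequality, $\|v_B\|_{p/2}\le V(\ell)$. Taking $L^{p/2}$ norms and using \eqref{err1} and \eqref{err2} proves the claim with $c_0=2^{-D}c$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{height} for $d\le4$]
Let $K$ be a large power of two, to be fixed below. Choose $\ep\in(0,1/8)$ so small that $K^\ep\le2$ and $(1-c_0)K^{4\ep}\le1-c_0/2$, and let $\alpha=\ep/4$. The ratio $u(r)=V(r)/\Sigma(r)^2$ is at most $1$. By Claim~\ref{gain},
\[
u(K^2\ell)\le(1-c_0/2)\,u(\ell)+CK^{-2/5}.
\]
So there is $m=m(K)$ such that $u(r)\le CK^{-2/5}$ for all scales $r\ge K^{2m}\rho_n$.

To pass from $V$ back to $\sigma$ we use the martingale inequality of \cite{Bur}:
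\[
\Big\|\sum_jd_j\Big\|_p\le C_p\Big\|\sum_j\ev[d_j^2\mid\mathcal F_{j-1}]\Big\|_{p/2}^{1/2}+C_p\Big(\sum_j\|d_j\|_p^p\Big)^{1/p}.
\]
Divide a column of side $Kr$ into $K^D$ columns $B_j$ of side $r$. Let $\mathcal F_j$ be generated by the outside of the large column and by $B_1,\dots,B_j$. The martingale differences of $f$ are $d_j=\ev[f-\ev_{B_j}f\mid\mathcal F_j]$. They satisfy $\|d_j\|_p\le\sigma(r)$ and $\|\ev[d_j^2\mid\mathcal F_{j-1}]\|_{p/2}\le V(r)$. Hence, for $K^{2m}\rho_n\le r\le n/K$,
\[
\sigma(Kr)\le C\big(K^DV(r)\big)^{1/2}+CK^{D/p}\sigma(r)\le CK^{-1/5}\Sigma(Kr).
\]
The constant does not depend on $K$ or $\ep$. Fix $K$ so that $CK^{-1/5}\le1/2$. Then $\sigma(r)\le\Sigma(r)/2$ at all scales $r\ge K^{2m+1}\rho_n$.

It remains to treat the scales $\rho_n\le r\le K^{2m+1}\rho_n$. If two configurations in $H_n$ agree outside a column of side $r$, their values of $f$ differ by at most $Cr^D$. So $\sigma(r)\le Cr^D$. Since $D/2+\ep<2$, we get $\sigma(r)r^{\ep-D/2}\le\rho_n^2/2$ for large $n$.

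Thus \eqref{envelope} is strict at every scale, and the minimality of $M$ forces $M=\rho_n^2\le4n^{\ep/2}$. In particular,
\[
\|f-\ev f\|_p=\sigma(n)\le4n^{(D-\ep)/2}.
\]
On $G_n$ we have $|f_0-\ev f|\le\sum_{i=1}^d|f_i-\ev f_i|$. Hence $\var f_0\le Cn^{D-\ep}$. Since $\phi=2n^{-d}f_0$, Theorem~\ref{main}(i) follows.

Lemma~\ref{moments} with $r=n$ gives $\|\osc(0,dn)\ind_{H_n}\|_{2p}\le Cn^{(5-d)/4-\ep/4}$. On $G_n$ the given Cheeger set minimizes some $F_i$ with $i\ge1$. We may take it as the chosen minimizer of $F_i$ whenever it is one. Theorem~\ref{height} now follows from Markov's inequality and symmetry.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{height} for $d\ge5$]
The bound $\var\phi\le Cn^{-(d+1)}$ follows from \eqref{apriori}. Fix a small $\delta>0$ and take $\alpha=\zeta_0=\delta/4$. Since $D\ge4$, \eqref{crude} shows that \eqref{hyp} holds with $\rho=\rho_n$, $q=\log^2n$ and $\Theta(r)=\rho_nr^{\zeta_0}$. By Claims~\ref{oscillation} and~\ref{flat},
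\begin{equation}\label{thin}
\pr\big(H_n,\ \osc(0,dn)\le n^\delta-2\big)\to1 .
\end{equation}
This gives Theorem~\ref{height} as before.

For the lower bound, divide the torus into horizontal layers $Z_j$ of equal thickness in $[n^\delta,2n^\delta]$. Say that a set \emph{touches} $Z_j$ if its boundary comes within distance $1$ of $Z_j$. Let $\mathcal D_j$ be the event
\[
\inf\{F_d(A'):A'\text{ touches at most four layers}\}<\inf\{F_d(A'):A'\text{ does not touch }Z_j\}.
\]
At most four of the events $\mathcal D_j$ can occur together. Indeed, a near minimizer of the left side must touch every $Z_j$ for which $\mathcal D_j$ occurs.

Let $\om^{(j)}$ be $\om$ together with an independent Poisson process of intensity $\iota=n^{-D/2-\delta}$ in $Z_j$. Its density with respect to $\pr$ is $(1+\iota/\lambda)^{N_j}e^{-\iota|Z_j|}$, where $N_j$ is the number of points in $Z_j$. This is at most $2$ whenever $N_j\le\lambda|Z_j|+|Z_j|^{1/2}\log n$. For $\om^{(j)}$ that condition fails with probability $o(1/n)$. Therefore, uniformly in $t$,
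\begin{equation}\label{sprinkle}
\sum_j\pr\big(\om^{(j)}\in\mathcal D_j,\ f(\om^{(j)})\le t\big)\le8\pr(f\le t)+o(1).
\end{equation}

By \eqref{thin}, with probability $1-o(1)$ the set $A$ touches at most four layers, and these contain at most $Cn^{D+\delta}$ points of $\om$. Let $b=n^{-\delta}$. By \eqref{density}, the part of $\partial A$ within distance $2b$ of $\om$ has area at most $Cn^{D+\delta}b^D=o(n^D)$. So some layer $Z_j$, with $j=j(\om)$, contains area $cn^D$ of $\partial A$ at distance more than $2b$ from $\om$. In this part of $\partial A$ we can find $cn^D$ points that are $b$-separated.

Consider the balls of radius $b/2$ about these points. Each receives a new point in $\om^{(j)}$ with probability at least $c\iota b^d$, independently. When it does, the weight on that ball drops by at least $\Psi(9b^2/4)-\Psi(b^2)\ge cb^2$. By \eqref{density}, $F_d(A)$ then drops by at least $cb^{D+2}$. Hence, with probability $1-o(1)$, the total drop is at least
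\[
\Delta=c\,\iota\,b^{d+D+2}n^D=cn^{D/2-(2d+2)\delta}.
\]
In that case $f(\om^{(j)})\le f(\om)-\Delta$. Also $\om^{(j)}\in\mathcal D_j$, because sets that do not touch $Z_j$ are unaffected. So \eqref{sprinkle} gives
\[
\pr(f\le t+\Delta)\le8\pr(f\le t)+o(1).
\]
Since $f_0\le f$ always, and $f_0=\min_{i\ge1}f_i$ on $G_n$, it follows that
\[
\pr(f_0\le t+\Delta)\le8d\,\pr(f_0\le t)+o(1).
\]
Take $t=\ev f_0-\Delta/2$ and apply Chebyshev's inequality to both sides. This yields $\var f_0\ge c\Delta^2$, that is, $\var\phi\ge cn^{-(d+1)-(4d+4)\delta}$. As $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Appendix}

Here we prove Lemmas \ref{slab} and \ref{local}. The first lemma goes back to Hadwiger \cite{Had}. We include a proof that uses the Gaussian comparison of \cite{BaM}.

\begin{lem}\label{torus}
If $E\subset\R^d/\Z^d$ and $0<|E|\le1/2$, then $\Per(E)\ge4|E|$. Equality holds only for coordinate slabs of width $1/2$.
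\end{lem}

\begin{proof}
By continuity, the torus can be cut into two halves perpendicular to $e_1$, in each of which $E$ has density $|E|$. Cut each half in the same way perpendicular to $e_2$, and continue. This gives $2^d$ cubes of side $1/2$, in each of which $E$ has density $|E|$.

Rescale one of them to $(0,1)^d$. Applying the normal distribution function in each coordinate maps Gaussian space onto this cube. The derivative of this map is diagonal, with entries at most $(2\pi)^{-1/2}$. Let $\mathcal I$ be the Gaussian isoperimetric profile, which is strictly concave with $\mathcal I(1/2)=(2\pi)^{-1/2}$. By the Gaussian isoperimetric inequality, the relative perimeter in the unit cube is at least $\sqrt{2\pi}\,\mathcal I(|E|)\ge2|E|$. Rescaling and summing gives the inequality.

In the case of equality, $|E|=1/2$ and the faces of the cubes carry no perimeter. Moreover, at almost every point of $\partial^*E$ with $\nu_i\ne0$, the $i$-th coordinate is at the midpoint of its cube. So $\nu$ is almost everywhere parallel to an axis. The Efron--Stein inequality now gives
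\[
\tfrac14=\var\ind_E\le\tfrac18\sum_i\int_{\partial^*E}|\nu_i|\,d\Hm=\tfrac18\Per(E)=\tfrac14 .
\]
Equality in the Efron--Stein inequality means that $\ind_E$ is a sum of functions of one coordinate. An indicator of this form depends on only one coordinate. Since $\Per(E)=2$, the set is a slab.
\end{proof}

For a configuration $\om$ in $\R^d$ and an open cube $U$, let
\[
P^r_\om(A';U)=\int_{\partial^*A'\cap U}a_\om(ry)\,d\Hm(y).
\]
We use the homogenization theorem for stationary ergodic surface tensions bounded between positive constants \cite{CDSZ,BR}. Since our medium is isotropic, it reads as follows.

\begin{thm}\label{homog}
Let $\om$ be a Poisson process of intensity $\lambda$ in $\R^d$. There is a constant $\beta>0$ such that, almost surely, $P^r_\om(\cdot\,;U)$ $\Gamma$-converges in $L^1(U)$ to $\beta\Per(\cdot\,;U)$ as $r\to\infty$.
\end{thm}

We now define $G_n$. A \emph{test} consists of an open cube $U$ with rational vertices, a finite union $E$ of such cubes, an integer $k\ge1$, and a matrix $\Lambda\in SL_d(\mathbb Q)$. Extend $\om$ periodically to $\R^d$. For $y\in\Z^d$ and an integer $r\in[n^\alpha/2,n]$, set
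\[
m(y,r)=\min_{A'}\big\{P^r_{\Lambda(\om-y)}(A';U)+k|(A'\triangle E)\cap U|\big\}.
\]
Let $\bar m$ be the same minimum with $\beta\Per(A';U)$ in place of the first term. Call $(y,r)$ \emph{admissible} if $\Lambda^{-1}((rU)^+)$ has diameter less than $n$. In that case $m(y,r)$ has the same law as for a Poisson process in $\R^d$, because $\det\Lambda=1$. By Theorem~\ref{homog} and compactness in $BV(U)$, its median tends to $\bar m$ as $r\to\infty$.

Dilate a minimizer by $r$. Its boundary in $rU$ has area $O(r^D)$. By comparison with the set obtained by removing a ball, it has area $O(1)$ in each unit ball. As in Lemma~\ref{basic}, \eqref{tal} gives
\[
\pr(|m(y,r)-\bar m|>\delta)\le4e^{-c\delta^2r^D}
\]
for large $r$, with $c$ depending on the test. Enumerate the tests. Let $G_n$ be the event that, for each of the first $k_n$ tests, $|m(y,r)-\bar m|\le1/k_n$ for all admissible $(y,r)$. By periodicity there are at most $n^{d+1}$ pairs to consider. So $\pr(G_n^c)\le e^{-n^{\alpha/2}}$ if $k_n\to\infty$ slowly enough.

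Along any sequence with $n\to\infty$, $\om\in G_n$ and $(y,r)$ admissible, the functionals $P^r_{\Lambda(\om-y)}(\cdot\,;U)$ then $\Gamma$-converge to $\beta\Per(\cdot\,;U)$. For the lower bound along a sequence converging to $E'$, use $P^r\ge m(y,r)-k|(\cdot\,\triangle E)\cap U|$, and let $E\to E'$ and then $k\to\infty$. For a recovery sequence for $E'$, take the minimizers in $m(y,r)$ with $|(E\triangle E')\cap U|\le k^{-2}$, and let $k\to\infty$ slowly.

\begin{lem}\label{blowup}
Consider a sequence with $n\to\infty$, $\om\in G_n$, a minimizer $A$ of $F_i$, a point $y$, and a radius $r\in[n^\alpha,n]$. Along a subsequence, $(A-y)/r$ converges in $L^1_{\rm loc}$ to a set $E$, and the boundaries converge locally in the Hausdorff metric.
\begin{enumerate}
\item[(a)] If $r=n$, then $E$ is a coordinate slab of width $1/2$ in the unit torus. It is perpendicular to $e_i$ if $i\ge1$.
\item[(b)] If $r/n\to0$, then $E$ minimizes perimeter under compact perturbations in $\R^d$. If $E$ is a half-space with normal $\nu$, then for every trace free $\mathsf E$, the rescaled measures $r^{-D}\,T:\mathsf E$ converge weakly to $\beta\,(I-\nu\otimes\nu):\mathsf E\ \Hm|_{\partial E}$.
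\end{enumerate}
\end{lem}

\begin{proof}
Rounding $y$ and $r$ to integers does not affect the limits. The density estimates of Lemma~\ref{basic} give compactness and the convergence of the boundaries. Passing to a further subsequence, let $\mu$ and $T^\infty$ be the weak limits of the rescaled measures $r^{-D}a_\om\Hm|_{\partial A}$ and $r^{-D}T$. The $\Gamma$-liminf inequality on small cubes gives $\mu\ge\beta\Hm|_{\partial^*E}$.

We will use the usual gluing argument. If two sequences of sets have the same $L^1$ limit in a cubical shell, then by the coarea formula one can switch from one to the other along a concentric cube in that shell, at a cost $o(1)$.

(a) Tile the two faces of a slab by small rational cubes centred on them. In each cube, glue in a recovery sequence for the slab. This gives $\limsup f_i/n^D\le2\beta$. Since $v(E)\ge c$, we deduce that $\Per(E)\le4v(E)$. By Lemma~\ref{torus}, equality holds and $E$ is a slab. The second term of $F_i$ must then be $o(n^D)$, which determines the direction when $i\ge1$.

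(b) Let $E'\triangle E$ be compactly contained in a rational cube $U$. Glue a recovery sequence for $E'$ into $(A-y)/r$ near $\partial U$. By \eqref{almost} and $r/n\to0$, we get $\mu(U)\le\beta\Per(E';U)$. So $E$ is a minimizer. Taking $E'=E$ gives $\mu=\beta\Hm|_{\partial^*E}$.

Suppose that $E$ is a half-space. Since $|T^\infty|\le C\mu$, we can write $T^\infty=\tau\mu$ with $\tau$ bounded. Take $\Lambda\in SL_d(\mathbb Q)$ near $I$, and a rational cube $U$ such that $W=\Lambda^{-1}U$ has $\mu(\partial W)=0$. Apply $\Lambda$ to both $A-y$ and $\om-y$. The computation that gave \eqref{semi} shows that the rescaled weighted perimeter of the image in $U$ is at most
\[
\mu(W)+(\Lambda-I):T^\infty(W)+C|\Lambda-I|^2\mu(W)+o(1).
\]
By $\Gamma$-convergence it is at least $\beta\Per(\Lambda E;U)-o(1)=|\Lambda^{-\mathsf T}\nu|\,\mu(W)-o(1)$. Shrinking $W$ to a Lebesgue point of $\tau$, we find that $\mu$-almost everywhere
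\[
|\Lambda^{-\mathsf T}\nu|\le1+(\Lambda-I):\tau+C|\Lambda-I|^2 .
\]
By density this holds for all $\Lambda\in SL_d(\R)$ near $I$, with equality at $I$. Differentiating at $I$ gives $\tau:\mathsf E=-\nu\cdot\mathsf E\nu=(I-\nu\otimes\nu):\mathsf E$ for every trace free $\mathsf E$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{slab}]
If no sequence $\delta_n\to0$ had the stated property, we could extract a sequence contradicting Lemma~\ref{blowup}(a).
\end{proof}

\begin{proof}[Proof of Lemma \ref{local}]
Suppose that (a) or (b) fails along a sequence. Apply Lemma~\ref{blowup} with $r=\rho$, taking $y$ on the relevant sheet above the centre of the offending cube or ball. The other sheet disappears in the limit. The limit $E$ is a perimeter minimizer with $0\in\partial E$. By the definition of $H_n(\rho)$, we have $\partial E\subset\{|z|\le\gamma(1+|x|)\}$. If $\gamma_0$ is small, De Giorgi's $\varepsilon$-regularity theorem \cite{Mag}, applied on balls of radius tending to infinity, shows that $E$ is a half-space.

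The slope $\varsigma$ of $\partial E$ is at most $\gamma/2$. By Lemma~\ref{blowup}(b), $\rho^{-D}T(S_Q):\mathsf E$ converges to
\[
\beta\sqrt{1+\varsigma^2}\,(I-\nu\otimes\nu):\mathsf E=\beta\sum_{i<d}\mathsf E_{ii}+O(\gamma)|\mathsf E| ,
\]
uniformly over trace free $\mathsf E$ of norm one. So (a) cannot fail if $C$ is large. Under the hypothesis of (b) we have $\varsigma\le\gamma/4$. The oscillation of the sheet over the ball of radius $\rho/2$ is then at most $(\gamma/4+o(1))\rho<\gamma\rho/2$. So (b) cannot fail either.
\end{proof}

\end{document}
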